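\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{Thm}[theorem]{Theorem}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{definition}
\newtheorem{Emp}[theorem]{}
\numberwithin{equation}{section}
\newcommand{\on}{\operatorname}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\act}{act}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
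\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bB}{\mathbf B}\newcommand{\bQ}{\mathbf Q}\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}\newcommand{\bU}{\mathbf U}\newcommand{\bO}{\mathbf O}
\newcommand{\br}{\mathbf r}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}\newcommand{\fC}{\mathfrak C}\newcommand{\fD}{\mathfrak D}
\newcommand{\fR}{\mathfrak R}\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\om}{\omega}\newcommand{\ka}{\kappa}\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}\newcommand{\al}{\alpha}\newcommand{\dt}{\delta}
\newcommand{\wt}{\widetilde}

\title{Endoscopy for perverse sheaves on loop Lie algebras}
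\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group. Bouthier, Kazhdan and Varshavsky constructed a perverse $t$-structure on the category of $\cL G$-equivariant sheaves on the compact regular semisimple locus of the loop Lie algebra $\cL\fg$. We show that the constructible sheaves split into blocks, indexed by the semisimple classes $\ka$ of the dual group. Suppose that the centralizer of $\ka$ is connected, which is automatic if $G$ has connected center. We then construct a $t$-exact equivalence between the block of $\ka$ and the stable block of the endoscopic group $H$, taken on the $G$-regular locus. It matches the coinvariants of the affine Grothendieck--Springer sheaves of $G$ and $H$. The proof describes equivariant sheaves as factorization modules over the homology of affine Springer fibers.
\end{abstract}

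\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Motivation and brief outline}

\begin{Emp}
{\bf Endoscopy for functions.} Over a local field, the conjugacy classes in a regular semisimple stable class are permuted by a finite abelian group. An invariant function therefore decomposes according to the characters $\ka$ of this group. Endoscopy relates the $\ka$-component to a stable function on another group $H$, which need not be a subgroup of $G$. The basic case is the fundamental lemma, proved by Ng\^o \cite{Ng}.

One reason to develop perverse sheaves on loop groups is to explain such identities (compare \cite[Introduction]{BKV2}). In this paper we show that for sheaves, endoscopy is an equivalence of categories.
\end{Emp}

\begin{Emp} \label{E:setting}
{\bf The geometric setting.} (a) Let $G$ be a connected reductive group over an algebraically closed field $k$. We assume that the characteristic of $k$ is zero or exceeds twice the Coxeter number of each simple factor. Put $E:=\overline{\mathbb Q}_\ell$. Let $T\subset B$ be a maximal torus and a Borel subgroup, $R$ the set of roots and $W$ the Weyl group. Put $\La:=X_*(T)$, $\wt W:=\La\rtimes W$ and $\check T:=\Hom(\La,E^\times)$. Let $\chi:\fg\to\fc$ be the Chevalley map and $\fD\in k[\fc]$ the discriminant.

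(b) As in \cite{BKV}, let $\fC_\bullet\subset\cL\fg$ be the locus where $\chi$ is integral and $\fD\neq 0$. Put
\[
\cY_G:=[\fC_\bullet/\cL G].
\]
Let $\cD_c(\cY_G)\subset\cD(\cY_G)$ be the $\infty$-categories of constructible and of all $\ell$-adic sheaves \cite[5.3.1]{BKV}. Let $\cY_{G,\le d}$ be the open locus $\val\fD\le d$, and let $\eta_d:\cY_{G,d}\to\cY_G$ be the reduced locus $\val\fD=d$.

(c) By \cite[7.1]{BKV}, the category $\cD(\cY_G)$ has a perverse $t$-structure. The affine Grothendieck--Springer sheaf $\cS_G:=\fp_!\om$, where $\fp:[\Lie(I)_\bullet/I]\to\cY_G$, is perverse and carries a $\wt W$-action. For a representation $V$ of $\wt W$ we put $\cS_{G,V}:=\cS_G\otimes^L_{\wt W}V$.

(d) For $\gamma\in\fC_\bullet(k)$, the group $\Pi_\gamma:=\pi_0(\cL G_\gamma)$ acts on the cohomology of the $!$-stalk $\cF_\gamma$ of every sheaf $\cF$. This group is a quotient of $\La$, canonically up to $W$. So each of its characters determines an element of $\check T/W$. For $\ka\in\check T$, let $\cD_c(\cY_G)_{[\ka]}$ be the full subcategory of those $\cF$ for which all characters occurring in all stalks lie over the orbit $[\ka]$. We call it the {\em block} of $\ka$. The block of $\ka=1$ is called {\em stable}.
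\end{Emp}

\begin{Emp} \label{E:endo}
{\bf The endoscopic group.} (a) Given $\ka\in\check T$, let $H$ be the connected reductive group with maximal torus $T$, roots $R_H:=\{\al\in R\mid\ka(\al^\vee)=1\}$ and the corresponding coroots. Whenever $H$ appears, we assume that
\begin{equation} \tag{C}
\text{the stabilizer of $\ka$ in $W$ is the Weyl group $W_H$.}
\end{equation}
This says that the centralizer of $\ka$ in the dual group is connected. By a theorem of Steinberg, it holds for all $\ka$ if $G$ has connected center.

(b) There is a finite map $\nu:\fc_H\to\fc$, and $\nu^*\fD=\pm\fD_H\fR^2$, where $\fR$ is the product of the positive roots outside $R_H$. Let $\cY_H\subset[\fC_{H,\bullet}/\cL H]$ be the open locus $\nu^*\fD\ne0$. We define $\cY_{H,\le d}$ and $\cY_{H,d}$ using $\nu^*\fD$, and we put $\rho:=\val\fR$.

(c) Kostant sections give finite \'etale maps $\nu_d:\cY_{H,d}\to\cY_{G,d}$ (see \ref{E:strata}). On $\cY_H$, the element $\ka$ defines a character of each $\Pi_\gamma$. A subscript $\ka$ denotes the generalized eigenspace of this character.
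\end{Emp}

\begin{Emp}
{\bf Main results.} The first result holds for every $G$.
\end{Emp}

\begin{Main} \label{T:A}
(a) Distinct blocks are orthogonal in all degrees. Every object of $\cD_c(\cY_G)$ is a direct sum of objects of the blocks, and the sum is finite over each $\cY_{G,\le d}$.

(b) The perverse $t$-structure restricts to $\cD_c(\cY_G)$ and to each block.
\end{Main}

\begin{Main} \label{T:B}
Assume (C). There is an equivalence of $\infty$-categories
\[
\Phi:\cD_c(\cY_G)_{[\ka]}\overset{\sim}{\longrightarrow}\cD_c(\cY_H)_{[\ka]},
\]
which is $t$-exact for the perverse $t$-structures, and there are functorial isomorphisms
\begin{equation} \label{Eq:Phi}
\eta_d^!\Phi(\cF)\simeq(\nu_d^!\eta_d^!\cF)_\ka[-2\rho].
\end{equation}
The same holds for $\cY_{G,\le d}$ and $\cY_{H,\le d}$.
\end{Main}

Since $\ka$ is a character of $\pi_0(\cL H)$, it defines a rank one local system on $\cY_H$. Twisting by its inverse identifies the target of $\Phi$ with the stable block of $H$. So for $G$ with connected center we obtain a $t$-exact {\em Jordan decomposition}
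\[
\cD_c(\cY_{G,\le d})\simeq\bigoplus_{[\ka]\in\check T/W}\cD_c(\cY_{H_\ka,\le d})_{[1]}.
\]
Likewise, the simple constructible perverse sheaves on $\cY_G$ correspond bijectively to pairs consisting of a class $[\ka]$ and a simple stable constructible perverse sheaf on $\cY_{H_\ka}$.

\begin{Main} \label{T:C}
Assume (C). Let $V$ be a finite-dimensional representation of $\wt W_H:=\La\rtimes W_H$ whose only generalized $\La$-weight is $\ka$, and let $V'$ be the induced representation of $\wt W$. Then $\Phi(\cS_{G,V'})\simeq\cS_{H,V}|_{\cY_H}$.
\end{Main}

\begin{Emp}
{\bf Remarks.} (a) On a single stratum Theorem \ref{T:B} is elementary. Its content is that the strata are glued in the same way on both sides. Note that the shift $2\rho$, which is the discriminant part of the transfer factor, is not locally constant on $\cY_H$.

(b) Earlier geometric forms of endoscopy compare particular complexes. Goresky, Kottwitz and MacPherson \cite{GKM1} compared the localized homology of unramified affine Springer fibers, assuming purity. Ng\^o \cite{Ng} compared Hitchin complexes (see also \cite{LN,GWZ}), and Yun \cite{Y1} extended this to parabolic Hitchin complexes with their Springer actions. Theorem \ref{T:B} concerns all constructible sheaves and all morphisms between them. Its proof does not use the fundamental lemma.

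(c) He, Heleodoro and Zhu \cite{HHZ} obtained a different Jordan decomposition, for tame character sheaves on $\cL G$, using endoscopy for affine Hecke categories (compare \cite{LY}). Their parameter is the monodromy along $T$. Ours records the action of centralizers, as in the stabilization of the trace formula, and we put no restriction on the depth.
\end{Emp}

\subsection{Factorization and abelianization}

\begin{Emp}
{\bf Outline of proofs.} (a) When $\val\fD$ jumps in a family, some zeros of $\fD$ run into the point $t=0$. We keep track of these zeros. Away from them, a Higgs field is the same as a torsor under the regular centralizer. Such torsors form a Picard stack $\bQ$, which is the same for $G$ and $H$ up to a change of base.

(b) The homology of affine Springer fibers at the moving zeros forms a factorization algebra $\cK_G$ on $\bQ$. We show that $\cD_c(\cY_G)$ embeds into the category of factorization $\cK_G$-modules (Theorem \ref{T:abel} and Proposition \ref{P:formal}).

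(c) On $\bQ$ there is no gluing between two characters unless they extend to a locally constant character on the whole cameral cover (Theorem \ref{T:orth}).

(d) The smallness estimates of \cite{BKV} give a morphism of factorization algebras $\cK_H[2\rho]\to\nu^!\cK_G$. Together with (c), they force it to be an isomorphism at $\ka$ (Theorem \ref{T:acyclic}). A second application of (c) identifies the categories of modules.
\end{Emp}

\begin{Emp}
{\bf Sources of the method.} The homomorphism $\nu^*J\to J_H$ of regular centralizers and the reduction to nodal cameral curves come from \cite{Ng}. Step (c) is a local substitute for the homotopy lemma of \cite{LN}. The morphism in (d) is a local version of Yun's endoscopic correspondence \cite{Y1}. Factorization modules are taken from \cite{BD,BFS}, and the use of Weierstrass divisors to study arcs from \cite{Dr}.
\end{Emp}

\subsection{Possible extensions}

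\begin{Emp}
{\bf What is not proved.} Without (C), one expects twisted forms of $H$ to appear, and we do not treat them. We work only on the regular semisimple locus, so we make no assertion about the transfer of arbitrary test functions. We also do not discuss Frobenius structures or the version for the group $\cL G$.
\end{Emp}

\subsection{Plan of the paper}
The first part fixes the sheaf theory (Section 1) and describes sheaves as factorization modules (Section 2). The second part proves the orthogonality theorem (Section 3), compares $\cK_H$ with $\cK_G$ (Section 4), and deduces the main results (Section 5). Three auxiliary proofs are given in the appendix.

\part{Abelianization}

\section{Preliminaries}

\subsection{Sheaves on prestacks}

\begin{Emp} \label{E:conv}
{\bf Conventions.} (a) We omit Tate twists. For sheaves, $\Hom$ denotes the complex of morphisms, and $\otimes$, $\boxtimes$ are the $!$-tensor products.

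(b) Bold capitals denote prestacks on affine schemes of finite type over $k$. We extend them to all $k$-algebras by filtered colimits. We put $\cD(\bX):=\lim_{S\to\bX}\cD(S)$, where $\cD(S)=\on{Ind}\cD^b_c(S,E)$ and the limit is taken along $!$-pullbacks. These categories satisfy $h$-descent, so they depend only on the $h$-sheafification of $\bX$.

(c) For a closed embedding $i$ with open complement $j$, there is a fiber sequence $i_*i^!\to\on{Id}\to j_*j^!$. The functors $i_*$ and $j_*$ preserve constructibility and commute with $!$-pullbacks \cite[Lemma 5.4.1]{BKV}.

(d) The {\em stalk} of a constructible $\cF$ at a geometric point $x$, not necessarily closed, is $\cF_x:=((\mathbb D\cF)_x)^\vee$. We extend this to $\cD(S)$ by continuity. By noetherian induction, stalks are jointly conservative.

(e) Unless the word ``perverse'' is used, the $t$-structure is the Verdier dual of the standard one, extended to ind-objects and to prestacks. Stalks, $!$-pullbacks, $\otimes$, $i_*$ and $j_*$ are $t$-exact.
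\end{Emp}

\begin{Lem} \label{L:basic}
(a) Let $\eta:Y\to V$ be a locally closed subscheme of codimension at least $c$ in a smooth scheme, and let $\cG\in\cD^{\ge0}(Y)$. Then $\Hom(\om_V,\eta_*\cG)$ lies in degrees $\ge2c$.

(b) Let $\pi:C\to S$ be proper with geometrically connected fibers, and let $\sigma_0,\sigma_1$ be sections. Then $(\sigma_0-\sigma_1)^{\otimes n}:\om_S\to(\pi_!\om_C)^{\otimes n}$ vanishes for $n>2\dim S$.
\end{Lem}

\begin{proof}
For constructible $A$ and $\cG$, the complex $\Hom(A,\cG)$ is dual to $R\Gamma_c$ of the ordinary tensor product of $A$ and $\mathbb D\cG$. For (a), we may assume that $\cG$ is constructible, and we take $A=E_Y[2\dim V]$. For (b), the map $\sigma_0-\sigma_1$ factors through the fiber $\cN$ of $\pi_!\om_C\to\om_S$, which lies in $\cD^{\le-1}$. We take $A=\om_S$ and $\cG=\cN^{\otimes n}$.
\end{proof}

\begin{Emp} \label{E:cohproper}
{\bf Cohomologically proper maps.} We call a morphism $f$ {\em cohomologically proper} if, after every base change, $f^!$ has a left adjoint $f_!$ which satisfies base change and the projection formula. This class contains ind-proper maps. It is closed under composition and under colimits in the source, and it is $h$-local on the target (see \cite[1.5]{Ga} and \cite[Proposition 5.3.7]{BKV}). By base change, $f_!$ commutes with $j_*$.
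\end{Emp}

\subsection{Strata and regular centralizers}

\begin{Emp} \label{E:gkm}
{\bf Root valuation strata} (see \cite{GKM2} and \cite[3.3, 3.4]{BKV}).

(a) The connected components of the reduced locus $\val\fD=d$ in $\cL^+\fc$ are the strata $\fc_{w,\br}$. Each has a finite \'etale covering $\ft_{w,\br}$, which has codimension $a_{w,\br}$ in the arc space of the twisted Cartan subalgebra $\ft_w$. Put
\[
c_w:=\dim\ft-\dim\ft^w,\qquad\dt_G:=(d-c_w)/2,\qquad\epsilon:=a_{w,\br}+c_w.
\]
The preimages of $\fc_{w,\br}$ in $\cL^+\fg$ and in $\Lie(I)$ have codimension $\dt_G+\epsilon$ \cite[Proposition 3.4.2, Corollary 3.4.9]{BKV}. The affine Springer fibers over $\fc_{w,\br}$ have dimension $\dt_G$, and their homology is finitely generated over $E[\Pi_\gamma]$ (see \cite{KL} and \cite[Corollary 4.3.4]{BKV}).

(b) We have $\epsilon=0$ only for $d=0$. We have $\epsilon=1$ exactly when $d\in\{1,2\}$ and a single pair of roots $\pm\al$ has positive valuation. For $d=2$ we then speak of a {\em node}.

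(c) Let $w\in W_H$, and let $a^H$ be the invariant of the $H$-stratum which contains $\ft_{w,\br}$. The image of $\ft_{w,\br}$ has codimension $a_{w,\br}-a^H$ in that stratum. By flatness \cite[Theorem 3.4.7]{BKV}, its preimages in $\cL^+\fh$ and $\Lie(I_H)$ have codimension $\dt_H+\epsilon$, with the same $\epsilon$ as for $G$. Moreover, $\dt_G=\dt_H+\rho$.
\end{Emp}

\begin{Emp} \label{E:strata}
{\bf Regular centralizers} (see \cite[Sections 2.1--2.5]{Ng}).

(a) Let $J$ be the regular centralizer over $\fc$. The Kostant section identifies $[\fg^{\on{reg}}/G]$ with the classifying stack of $J$. Where $\fD\ne0$, we have $J=\ft\times^WT$. There is a homomorphism $\nu^*J\to J_H$, which is the obvious identification where $\nu^*\fD\ne0$. By the Galois description of $J$, it is an isomorphism where $\fR\ne0$.

(b) Over a reduced base, two points of $\cY_{G,d}$ with the same invariants are \'etale locally isomorphic \cite[Corollary 4.1.10]{BKV}. So, up to nilpotents, the Kostant section identifies $\cY_{G,d}$ with the classifying stack of $\cL J$ over the locus $\val\fD=d$ in $\cL^+\fc$. The same holds for $H$.

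(c) Over this locus, the $W$-torsor on the punctured disc is \'etale locally a disjoint union of Kummer coverings \cite[Lemma B.3.2]{BKV}. Hence $\cL^+\nu$ is finite \'etale on the reduced loci. Its base change is the map $\nu_d$ of \ref{E:endo}(c).
\end{Emp}

\section{Equivariant sheaves as factorization modules}

Everything in this section applies equally to $H$, with $\fD$ replaced by $\nu^*\fD$.

\subsection{Semi-local stacks}

\begin{Emp} \label{E:discs}
{\bf Henselian discs.} Let $\Div=\bigsqcup_d\Div^d$ be the scheme of monic polynomials in $t$. We view its $S$-points as divisors $Z\subset\A^1_S$. Our objects have an {\em unmarked} version, where $Z^+:=Z$, and a {\em marked} version, where $Z^+:=Z+[0]$. Let $D$ be the henselization of $\A^1_S$ along $Z^+$, and put $D^*:=D\smallsetminus Z^+$.

A decomposition of $Z^+$ into disjoint divisors decomposes $D$. We write $A\{t\}$ for the henselization of $A[t]$ along $t=0$. Let $(A,\fm)$ be henselian local. Then every element of $A\{t\}$ which is nonzero modulo $\fm$ is a unit times a monic polynomial congruent to a power of $t$. We call this {\em Weierstrass preparation}.
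\end{Emp}

\begin{Emp} \label{E:stacks}
{\bf Construction.} (a) In the unmarked case we consider three prestacks over $\Div$.
\begin{itemize}
\item $\bB$ classifies pairs $(Z,a)$, where $a\in\fc(D)$ and $\fD(a)$ generates the ideal of $Z$.
\item $\bQ$ classifies triples $(Z,a,P)$, where $(Z,a)\in\bB$ and $P$ is a $J_a$-torsor on $D^*$.
\item $\bX$ classifies pairs $(Z,\phi)$ with $\phi\in\fg(D)$ and $(Z,\chi(\phi))\in\bB$, modulo $G(D)$.
\end{itemize}

(b) In the marked case we define $\bB^\circ$, $\bQ^\circ$ and $\bX^\circ$ in the same way, except that $\bX^\circ$ has Iwahori level at $0$. That is, $\phi(0)\in\Lie B$, and we divide by $\{g\in G(D)\mid g(0)\in B\}$. Finally, $\bY$ classifies $\phi\in\fg(D\smallsetminus0)$ with $(Z,\chi(\phi))\in\bB^\circ$, modulo $G(D\smallsetminus0)$.

(c) By \ref{E:strata}(a), restriction to $D^*$ defines maps $\bX\to\bQ$ and $\bX^\circ\to\bY\to\bQ^\circ$. We denote all the maps to $\bQ$ and $\bQ^\circ$ by $q$. For $S$ over $\bB$ or $\bB^\circ$, we write $\bQ_S$ for the base change of $\bQ$ or $\bQ^\circ$.

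(d) Let $\Sigma$ be the closed locus in $\bB$ or $\bB^\circ$ where $Z^+$ is a single point. We write $i$ for its embedding, $j$ for the embedding of its complement, and use the same letters after base change. Up to universal homeomorphism, $\Sigma$ is given by $Z=d[v]$, with $v=0$ in the marked case.
\end{Emp}

\begin{Lem} \label{L:proper}
(a) The maps $\bX\to\bQ$ and $\bX^\circ\to\bQ^\circ$ are ind-proper and surjective, $h$-locally on the target. Their geometric fibers are the products of the affine Springer fibers at the points of $Z^+$.

(b) The map $\bY\to\bQ^\circ$ is cohomologically proper. Over $\Sigma$ it is an isomorphism after $h$-sheafification.
\end{Lem}

\begin{proof}
(a) An $S$-point of the target gives a Higgs bundle on $D^*$ with underlying bundle $P\times^JG$. The fiber classifies its extensions to $D$, with a compatible Borel reduction at $0$ in the marked case. This gives the description of geometric fibers. They are nonempty, because tori over fields of dimension $\le1$ have trivial $H^1$.

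We claim that, $h$-locally on $S$, the bundle extends to the henselization along a larger divisor $Z'\supset Z^+$, minus $Z^+$, and is trivial outside $Z'$. Valuation rings with algebraically closed fraction field are a conservative family of points for the $h$-topology \cite{GK}, and our functors commute with filtered colimits. So we may replace $S$ by such a ring $(A,\fm)$, and assume that $D=\Spec A\{t\}$.

The localization $A'$ of $A\{t\}$ at $\fm A\{t\}$ is local and ind-\'etale over the Gauss valuation ring. Hence it is a valuation ring, whose fraction field has dimension $\le1$. Over this field $P$ is trivial. Since $G/B$ is proper, our bundle has a $B$-reduction over the local ring $A'$, so it is trivial over $A'$. It is therefore trivial after inverting an element which is nonzero modulo $\fm$. Weierstrass preparation gives the claim.

The trivialization embeds the functor of extensions into the Beilinson--Drinfeld Grassmannian along $Z'$. Its image is defined by two conditions: the tautological isomorphism extends over $Z'\smallsetminus Z^+$, and the Higgs field has no poles. The second is closed. The first says that certain polar parts are killed by some power of the equation of $Z^+$, so it is an increasing union of closed conditions. This proves (a).

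(b) The fibers of $\bX^\circ\to\bY$ are closed in the affine flag variety and nonempty. So this map is ind-proper and surjective, hence an $h$-covering. Thus $\bY$ is the colimit of its \v Cech nerve, whose terms are cohomologically proper over $\bQ^\circ$ by (a). Over $\Sigma$ we have $D^*=D\smallsetminus0$, so $\bY\to\bQ^\circ$ is fully faithful there. It is an $h$-covering by (a).
\end{proof}

\subsection{Factorization modules}

\begin{Emp} \label{E:fact}
{\bf Definitions.} (a) For disjoint divisors we have $\bQ_{Z_1+Z_2}=\bQ_{Z_1}\times\bQ_{Z_2}$. If $Z_1$ is disjoint from $Z_0+[0]$, then $\bQ^\circ_{Z_0+Z_1}=\bQ^\circ_{Z_0}\times\bQ_{Z_1}$. The pair $(\bX,\bY)$ has the same structure.

(b) A {\em factorization algebra} is an object $\cA\in\cD(\bQ)$ with $\cA_\emptyset=E$ and coherently associative isomorphisms $\cA_{Z_1+Z_2}\simeq\cA_{Z_1}\boxtimes\cA_{Z_2}$. An {\em $\cA$-module} is an object $\cM\in\cD(\bQ^\circ)$ with coherently associative isomorphisms $\cM_{Z_0+Z_1}\simeq\cM_{Z_0}\boxtimes\cA_{Z_1}$.

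Formally, the loci of disjointness in $\bQ^\circ\times\bQ^n$ form a simplicial prestack, whose terms are \'etale over $\bQ^\circ$. The category $\Mod(\cA)$ is the totalization of the categories of sheaves on these terms, where pullback along the face forgetting the last divisor is twisted by $\cA$. Using only divisors of total degree $\le d$, we obtain categories $\Mod_{\le d}(\cA)$, whose limit is $\Mod(\cA)$.

(c) By Lemma \ref{L:proper}, $\cK_G:=q_!\om_{\bX}$ is a factorization algebra. Its stalks are tensor products of the homology complexes of spherical affine Springer fibers.
\end{Emp}

\begin{Lem} \label{L:glue}
An object $\cM\in\Mod_{\le d-1}(\cA)$ determines by factorization a sheaf $\cM'$ on the part of $\bQ^\circ$ where $\deg Z=d$ and $Z\ne d[0]$. Put $\cM^\sharp:=j_*\cM'$. Then $\Mod_{\le d}(\cA)$ is the category of triples
\[
\cM\in\Mod_{\le d-1}(\cA),\qquad\cF\in\cD(\bQ^\circ_{d[0]}),\qquad\xi:\cM^\sharp\to i_*\cF[1].
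\]
The same holds for the pair $(\bX,\bY)$.
\end{Lem}

\begin{proof}
Let $Z$ be a divisor of degree $d$ over a connected $S$. Consider the decompositions $Z=Z_0+Z_1$ as in \ref{E:fact}(a), with $Z_1\ne\emptyset$. They form a poset which is either empty or has an element with largest $Z_1$. By Hensel's lemma, it is nonempty \'etale locally near $s$ if and only if $Z_s\ne d[0]$.

By \'etale descent, the sheaves $\cM_{Z_0}\boxtimes\cA_{Z_1}$ therefore glue to a sheaf $\cM'$. For the same reason, the factorization data on a sheaf $\cM_d$ in degree $d$ amount to an isomorphism $j^!\cM_d\simeq\cM'$. Now put $\cF:=i^!\cM_d$ and use \ref{E:conv}(c).
\end{proof}

Let $\cY_G^h$ be the prestack on schemes of finite type defined like $\cY_G$, with $A[[t]]$ replaced by $A\{t\}$.

\begin{Thm} \label{T:abel}
There is an equivalence $\cD(\cY^h_G)\simeq\Mod(\cK_G)$. It identifies restriction to the locus $\val\fD=d$ with restriction to $\bQ^\circ_{d[0]}$.
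\end{Thm}

\begin{proof}
The category $\Mod(\om_{\bX})$ is the category of sheaves on the colimit of the simplicial prestack attached to $(\bX,\bY)$. For connected $S$, the $S$-points of this colimit form the classifying space of a category. Its objects are the points of $\bY(S)$, and its morphisms discard components of $Z^+$ not containing $0$. Discarding all such components retracts it onto the groupoid of points with connected $Z^+$.

Over a strictly henselian local ring, Weierstrass preparation identifies this groupoid with the points of $\cY^h_G$. So the colimit and $\cY_G^h$ have the same \'etale sheafification, and $\cD(\cY^h_G)\simeq\Mod(\om_{\bX})$.

By base change and the projection formula, $q_!$ defines a functor $\Mod(\om_{\bX})\to\Mod(\cK_G)$, which commutes with $\cM\mapsto\cM^\sharp$. By Lemma \ref{L:proper}(b), the map $q$ is an isomorphism over $\Sigma$. Hence
\[
\Hom(q_!\cM^\sharp,i_*\cF)=\Hom(\cM^\sharp,q^!i_*\cF)=\Hom(\cM^\sharp,i_*\cF).
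\]
By Lemma \ref{L:glue} and induction, $q_!$ is an equivalence on each $\Mod_{\le d}$.
\end{proof}

\subsection{Formal and henselian loops}

\begin{Prop} \label{P:formal}
(a) The pullback $\cD_c(\cY_G)\to\cD(\cY^h_G)$ is fully faithful, and so are its analogs for $\cY_{G,\le d}$ and $\cY_{G,d}$. Its image consists of the objects whose restriction to each locus $\val\fD=d$ comes from $\cD_c(\cY_{G,d})$.

(b) The description \ref{E:strata}(b) also holds for henselian loops.
\end{Prop}

\begin{proof}
(a) Limits preserve full faithfulness, so it suffices to treat the terms $(\cL G)^n\times\fC_\bullet$ of the bar construction. Cover $\cL G$ by the translates of the big cell under $G(k[t,t^{-1}])$. This presents each term as a colimit of schemes $U$, finitely presented over the arc space of an affine space, compatibly with the henselian subfunctors.

For large $N$ we have $U=U_N\times V$ and $U^h=U_N\times V^h$. Here $U_N$ is of finite type, and $V$, $V^h$ are powers of the functors $t^NA[[t]]$, $t^NA\{t\}$. Any two constructible sheaves on $U$ come from some $U_N$. Scalar multiplication contracts both $V$ and $V^h$. By $\A^1$-invariance, morphisms on $U$ and on $U^h$ are both computed on $U_N$.

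On $\cY^h_{G,\le d}$ every object is a finite extension of $*$-extensions of its restrictions to the strata. This gives the description of the image, by \ref{E:conv}(c) and passage to the limit.

(b) Let $A$ be reduced, and let $\phi\in\fg(A\{t\}[1/t])$ be a point of the stratum. \'Etale locally, $\phi$ is conjugate to the Kostant section by some $g\in G(A((t)))$, and $g=g'g''$ with $g'\in G(A\{t\}[1/t])$ and $g''\in G(A[[t]])$. Then $\on{Ad}_{g'}^{-1}\phi\in\fg^{\on{reg}}(A\{t\})$. It defines a torsor under the smooth group $J_a$ on $A\{t\}$, which is trivial \'etale locally on $A$.
\end{proof}

\part{Endoscopy}

\section{Orthogonality}

In this section the marked and unmarked cases are treated together, and we omit the superscript $\circ$.

\subsection{Flat characters}

\begin{Emp} \label{E:Pi}
{\bf The action on stalks.} For $S\to\bB$, let $\wt D^*\to D^*$ be the $W$-torsor pulled back from $\ft\to\fc$. It splits $J_a$, so there is a norm map $\Nm:\on{Res}_{\wt D^*/D^*}T\to J_a$.

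Let $x$ be a geometric point of $\bB$, with field $K$. All points of $\bQ$ over $x$ are isomorphic, so we may speak of stalks at $x$. Each component $b$ of $\wt D^*$ has the form $\Spec K\{\tau\}[1/\tau]$. For $\la\in\La$ put $\la_b:=\Nm(\la(\tau))$.

A unit $f(\tau)$ is joined to $1$ by the family $f(s\tau)$ and by $\mathbb G_m$. Hence norms of units act trivially on the cohomology of stalks. It follows (see \cite[Section 7]{Ko}) that $J_a(D^*)$ acts on this cohomology through the group
\[
\Pi_x=(\La\otimes\mathbb Z[\pi_0(\wt D^*)])_W,
\]
generated by the $\la_b$. It is the product of the groups $\Pi_\gamma$ over the points of $Z^+$.
\end{Emp}

\begin{Emp} \label{E:flat}
{\bf Definitions.} (a) A {\em flat character} over $S$ is a locally constant $W$-equivariant map $\theta:\wt D^*\to\check T$. Over a geometric point $x$, this is the same as a character of $\Pi_x$.

(b) A sheaf $\cM$ is {\em $\theta$-acyclic at $x$} if $H^*(\cM_x)$ vanishes after localization at the maximal ideal $\fm_\theta\subset E[\Pi_x]$. A bounded sheaf on $\bQ_S$ is {\em of type $\theta$} if a fixed power of $\fm_\theta$ kills the cohomology of all its stalks.

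(c) Let $S$ be reduced and map to $\Sigma$. By Abhyankar's lemma \cite[XIII, Appendice I]{SGA1}, $\wt D^*$ is locally on $S$ a disjoint union of Kummer coverings. The elements $\la_b$ are then defined over $S$, and act on the identity functor of $\cD(\bQ_S)$. So a constructible sheaf on $\bQ_S$ is \'etale locally a finite direct sum of sheaves of various types $\theta$. The same holds on the formal strata $\cY_{G,d}$.

(d) Let $S$ be normal and integral, with $\Sigma_S\ne\emptyset$. Then $D$ is normal and connected, so $D^*$ is connected. Hence a flat character takes values in one $W$-orbit, and two flat characters which agree at one point of $\wt D^*$ are equal.
\end{Emp}

The following version in families of the Katz--Gabber extension \cite{Ka} is proved in Section \ref{S:patch}.

\begin{Lem} \label{L:patch}
\'Etale locally near a closed point of $\Sigma_S$, the torsor $\wt D^*$ is the restriction of a $W$-torsor on $\A^1_S\smallsetminus Z^+$.
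\end{Lem}

\subsection{The orthogonality theorem}

\begin{Thm} \label{T:orth}
Let $S\to\bB$ be a scheme of finite type. Let $\theta$ be a flat character over $\Sigma_S$, let $\cF\in\cD(\bQ_{\Sigma_S})$ be of type $\theta$, and let $\cM\in\cD(\bQ_S)$ be bounded. Assume the following.

$(*)$ If $S'$ is a normal integral $S$-scheme of finite type, and $\theta'$ is a flat character over $S'$ which equals $\theta$ over some point of $\Sigma_{S'}$, then $\cM$ is $\theta'$-acyclic at the generic point of $S'$.

Then $\Hom(\cM,i_*\cF)=0$.
\end{Thm}

\begin{proof}
{\bf Step 1: reductions.} We may assume that $\cM$ and $\cF$ lie in the heart. For $S'\to S$, let $\cH(S')$ be the complex $\Hom(\cM,i_*\cF)$ computed on $\bQ_{S'}$. This is an $h$-sheaf of complexes in degrees $\ge0$. We prove that $\cH(S')=0$ by induction on $n=\dim S'$.

On schemes of dimension $\le n$, the lowest nonzero cohomology presheaf of $\cH$ injects under \'etale coverings and under finite surjections. We may therefore pass to such coverings. Renaming $S'$, we assume that $S$ is normal and integral, and we may shrink it \'etale locally around a point of $\Sigma_S$. For every dense open $\jmath:U\to S$, the induction hypothesis gives
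\[
\cH(S)=\Hom(M,F),\qquad M:=\jmath_*\jmath^!\cM,\qquad F:=i_*\cF.
\]

{\bf Step 2: a proper curve.} Let $C$ be the normalization of $\PP^1_S$ in the torsor of Lemma \ref{L:patch}. Pass to a finite covering of $S$, normalize again, and shrink $U$. Then $C_U$ is smooth over $U$, and the reduced preimage of $Z^+$ in it is a disjoint union of sections $p$. Since $S$ is normal and $Z^+$ is finite, each $p$ extends to $S$.

By Abhyankar's lemma, $C$ is smooth over $S$ near the preimage of $\infty$. After shrinking $S$, this preimage is a disjoint union of sections $\infty_b$. Every connected component $C'$ of $C$ contains one of them, so its generic fiber is geometrically connected. By Zariski's connectedness theorem, so are all its fibers.

Over $\Sigma_S$ the torsor is a tame covering of a punctured affine line. After shrinking, it is a disjoint union of Kummer coverings, one for each $b$. They extend to finite maps $\PP^1_b\times(\Sigma_S)_{\on{red}}\to C$. These maps cover $C$ over $\Sigma_S$, because the fibers of $C$ have no isolated points. The lines can meet only at their origins. Hence over $\Sigma_S$ each $C'$ is, up to universal homeomorphism, a constant union of lines $\PP^1_b$ with all origins identified.

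{\bf Step 3: the Abel--Jacobi map.} Fix $\la\in\La$. A point $u$ of $C$ defines a Cartier divisor on $\wt D^*$, since $\wt D^*$ is pro-\'etale over the smooth locus of $C$. Twisting by the $J_a$-torsor $\Nm(\la(\cO(-u)))$ gives a map
\[
\act:C\times_S\bQ_S\to\bQ_S.
\]
The divisor is empty when $u$ lies over $Z^+$. It is also empty when $u$ lies over the complement of $Z^+$, because $D$ is henselian. On each of these two loci, $\act$ is canonically the projection $\pr$. We call these the {\em inner} and the {\em outer} identification.

Let $Y$ be one of the smooth curves $C_U$ or $\PP^1_b\times(\Sigma_S)_{\on{red}}$, and let $\cG$ be an object of the heart over its base. We claim that the outer identification $\pr^!\cG\simeq\act^!\cG$ extends to an isomorphism $\vartheta$ over $Y$. We also claim that on a section $p$ over $Z^+$, it equals $\la_p$ in terms of the inner identification.

Indeed, let $\tau$ be a local coordinate at $p$. For $u$ near $p$, the section $(\tau-\tau(u))/\tau$ trivializes $\cO(-u)$ on the punctured disc at $p$. At $u=p$ it gives the inner identification. For $u\ne p$, it differs from the outer one by $\tau$ times a unit. Norms of units act trivially on objects of the heart, by \ref{E:Pi}. So this trivialization, composed with $\la_p$, glues with the outer identification. This proves the claim.

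Taking $Y=C_U$ and applying $\jmath_*$, we obtain $\vartheta_M:\pr^!M\simeq\act^!M$. For $\cF$, the isomorphisms $\vartheta\circ\la_b^{-1}$ on the lines $\PP^1_b$ are the identity at the origins. By Step 2 they glue to $\vartheta_F:\pr^!F\simeq\act^!F$.

{\bf Step 4: the homotopy.} Let $p$ and $\infty_b$ lie on the same component $\pi:C'\to S$. For $\varphi\in H^*\cH(S)$, consider $\vartheta_F^{-1}\circ\act^!(\varphi)\circ\vartheta_M$. It is a class in
\[
\Hom(\pr^!M,\pr^!F)=\Hom(M\otimes\pi_!\om_{C'},F).
\]
Its restriction to $p$ is $R(\varphi):=\varphi\circ\la_p$, and its restriction to $\infty_b$ is $L(\varphi):=\la_b\circ\varphi$.

Iterating $m$ times gives a class in $\Hom(M\otimes(\pi_!\om_{C'})^{\otimes m},F)$. Its pullback under $(p-\infty_b)^{\otimes m}$ is $(R-L)^m\varphi$. By Lemma \ref{L:basic}(b), the operator $R-L$ is nilpotent. The operators $R$ and $L$ commute, and $\cF$ has type $\theta$. Hence $R-\theta(b)(\la)$ is nilpotent on $H^*\cH(S)$.

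{\bf Step 5: conclusion.} Suppose that $\cH(S)\ne0$. Every component $C'$ contains some section $p$, so by Step 4 the value $\theta(b)$ depends only on the component containing $\infty_b$. Thus $\theta$ extends to a flat character $\theta'$ over $S$. Let $\Pi$ be the group of the generic point. It acts on $M$, and by Step 4 the module $H^*\cH(S)$ is $\fm_{\theta'}$-power torsion.

Form the Koszul complex of $M$ with respect to generators of $\fm_{\theta'}$. By $(*)$, its generic stalk vanishes. It is therefore the filtered colimit of its $!$-restrictions to proper closed subsets of $S$. By the induction hypothesis, it is left orthogonal to $F$. So the Koszul complex of $\cH(S)$ is acyclic. As $H^*\cH(S)$ is $\fm_{\theta'}$-power torsion, this forces $\cH(S)=0$.
\end{proof}

\subsection{Passage to the endoscopic base}

\begin{Emp} \label{E:lifts}
{\bf Lifts and characters.} The map $\nu$ induces $\nu:\bB_H\to\bB$, and $\bQ_H=\bQ\times_{\bB}\bB_H$ by \ref{E:strata}(a). By (C), lifts of $a|_{D^*}$ to $\fc_H$ correspond to flat characters with values in $W\ka\simeq W/W_H$. In particular, $\bB_H$ carries a tautological flat character, which we denote by $\ka$.

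Since $\fc_H\to\fc$ is finite, such a lift extends over $D$ if $S$ is normal. It also extends if $S$ is reduced and $Z=d[v]$, because its polar coefficients vanish at all points. Thus over $\Sigma$ the map $\nu$ is finite \'etale, up to universal homeomorphism.
\end{Emp}

The next lemma is proved in Section \ref{S:newton}.

\begin{Lem} \label{L:newton}
The map $\nu:\bB_H\to\bB$ is affine, of finite type and unramified.
\end{Lem}

\begin{Cor} \label{C:orth}
Let $\cF$ be a sheaf of type $\ka$ on the part of $\bQ_H$ over $\Sigma$.

(a) If $\cN\in\cD(\bQ_H)$ is bounded and $\ka$-acyclic at all points, then $\Hom(\cN,i_*\cF)=0$.

(b) If $\cM\in\cD(\bQ)$ is bounded, then the natural map $\Hom(\cM,i_*\nu_*\cF)\to\Hom(\nu^!\cM,i_*\cF)$ is an isomorphism.
\end{Cor}

\begin{proof}
(a) We may base change to a scheme $S\to\bB_H$. By \ref{E:flat}(d), the character $\theta'$ in $(*)$ equals $\ka$. So Theorem \ref{T:orth} applies.

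(b) We may work on a scheme $S\to\bB$, \'etale locally near a point of $\Sigma_S$. By Lemma \ref{L:newton} and \cite[Tag 04HG]{St}, $S\times_{\bB}\bB_H$ is then a disjoint union of closed subschemes $S_\beta\subset S$ containing $(\Sigma_S)_{\on{red}}$, and of a part lying outside $\Sigma_S$.

Accordingly, $\nu_*\cF=\bigoplus\cF_\beta$, where $\cF_\beta$ has the type $\theta_\beta$ defined by $S_\beta$. Let $j_\beta$ be the embedding of $S\smallsetminus S_\beta$. The fiber of our map is $\bigoplus_\beta\Hom(j_{\beta*}j_\beta^!\cM,i_*\cF_\beta)$. Let $(S',\theta')$ be as in $(*)$ for $\theta_\beta$. By \ref{E:lifts}, $\theta'$ lifts the connected scheme $S'$ to the piece $S_\beta$. So $j_{\beta*}j_\beta^!\cM$ vanishes on $S'$, and Theorem \ref{T:orth} applies.
\end{proof}

\section{Comparison of factorization algebras}

\subsection{The codimension estimate}

\begin{Emp} \label{E:e}
{\bf Notation.} For a geometric point of $\bB$, $\bB_H$ or their marked versions, we sum the invariants $\dt_G,\dt_H,\rho,\epsilon$ of \ref{E:gkm} over the points of $Z^+$. The sum $\rho$ is the degree of the divisor of $\fR$, so it is now locally constant. Put
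\[
e:=\epsilon-\#\{\text{unmarked points of }Z^+\}.
\]
By \ref{E:gkm}(b), every point contributes a nonnegative amount to $e$. A marked point which lies in $Z$ contributes at least $1$. The locus $e=0$ in $\bB$ is open. Indeed, it is defined by requiring that $Z$ have multiplicities $\le2$, and that at most one pair of roots vanish at each point of $Z$.
\end{Emp}

\begin{Prop} \label{P:estimate}
Let $\bX'$ be \'etale over one of $\bX$, $\bX^\circ$, $\bX_H$, $\bX^\circ_H$. Put $c:=\dt_G+e$ in the first two cases and $c:=\dt_H+e$ in the others. On $\bX_H$, increase $c$ by $1$ at the points where $e=0$ and $\phi$ is not everywhere regular.

If the stalk of $\cG\in\cD(\bX')$ at each point $x$ lies in degrees $\ge n-2c(x)$, then $\Hom(\om,\cG)$ lies in degrees $\ge n$.
\end{Prop}

\begin{proof}
Fix $\deg Z$. We show that $\bX'$ is a colimit of smooth schemes in which each locus $c=m$ has codimension at least $m$. The assertion then follows from Lemma \ref{L:basic}(a), since limits preserve lower bounds. This property passes to \'etale maps, so it suffices to treat the four prestacks themselves.

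Let $\bO\to\Div$ be the functor of functions on $D$, and let $V=\Spec A$ be a scheme over $\Div$. We claim that $V\times_{\Div}\bO^l$ is a colimit of schemes $V\times\A^m$, that is, it is left Kan extended from polynomial $A$-algebras (compare \cite[Appendix A]{EHKSY}). For this it suffices that $\bO$ send a simplicial polynomial resolution $A_\bullet\to A'$ to a trivial Kan fibration. The $m$-th matching object of $A_\bullet$ is a finite limit of quotients of $A_m$, and $A_m$ surjects onto it. On quotients of $A_m$, the functor $\bO$ is the tensor product with the flat $A_m$-module $\bO(A_m)$. The claim follows.

Let $f$ be the equation of $Z^+$. Choose $N\ge2$ such that all strata which occur are defined by $N$-jets. Write $\phi=\phi_0+f^N\phi_1$, where $\phi_0$ is a polynomial of degree $<N\deg f$. The pairs $(Z,\phi_0)$ form a scheme $P$, and $c$ is a constructible function on $P$. By Hensel's lemma, $P$ is \'etale over the vector space of all such $\phi_0$.

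Similarly, $G(D)$ is the product of the smooth scheme $G(Z^+)$ and of $\bO^{\dim G}$. To see this, lift the universal point of $G(Z^+)$, and use the big cell on the kernel. The same holds with Iwahori level. So the terms of the bar construction of our quotient have the form $V\times_{\Div}\bO^l$, with $V$ smooth over $P$.

It remains to estimate codimensions in $P$. If the points $v$ of $Z^+$ are fixed, the $N$-jets of $\phi_0$ at these points are independent. By \ref{E:gkm}, prescribing the stratum at $v$ imposes $\dt_v+\epsilon_v$ conditions. Each unmarked point contributes one parameter. This gives codimension at least $\dt+e$.

Finally, the non-regular locus of $\fh$ has codimension $3$. So an unmarked point where $\phi$ is not regular contributes at least $2$ to the codimension, whereas $\dt_v\le1$ when $e=0$.
\end{proof}

\subsection{The endoscopic morphism}

\begin{Emp} \label{E:rigid}
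{\bf Rigidity.} Let $\bU\subset\bX_H$ be the open locus where $e=0$ and $\phi$ is everywhere regular. Put $\cG:=q^!\nu^!\cK_G[-2\rho]$, so that
\[
\Hom(\cK_H[2\rho],\nu^!\cK_G)=\Hom_{\bX_H}(\om,\cG).
\]
The stalks of $\cG$ lie in degrees $\ge-2\dt_G+2\rho=-2\dt_H$. We have $c\ge\dt_H$ everywhere, and $c\ge\dt_H+1$ outside $\bU$. By Proposition \ref{P:estimate}, this complex has no negative cohomology, and its $H^0$ is unchanged by restriction to $\bU$. The same holds after an \'etale base change of $\bB_H$.
\end{Emp}

\begin{Emp} \label{E:Gamma}
{\bf Construction.} (a) An everywhere regular $G$-Higgs field is a $J$-torsor on $D$. Over $\bB_H$, it induces a $J_H$-torsor, that is, an everywhere regular $H$-Higgs field with the same image in $\bQ$. Let $\mathbf C\subset\bU\times_{\bQ}\bX$ be the fiberwise closure, over $\bU$, of the locus of pairs obtained in this way. We claim that, \'etale locally and up to nilpotents, $\mathbf C\simeq\bU\times(\PP^1)^\rho$.

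Since $e=0$, the divisor $Z$ is locally a disjoint union of a part where $\fR$ is invertible and of $\rho$ nodes $2[v]$. At each of these nodes $\fR$ has a simple zero and $\fD_H$ is invertible. On the first part $J=J_H$, so $\mathbf C$ is a section.

Near a node $v$, lift $a$ to $x\in\ft(D)$. Then $J_H=T$, and exactly one pair of roots $\pm\al\notin R_H$ vanishes at $v$, to first order. The Kostant section is conjugate over $D$ to $x+e_\al$, which is conjugated to $x$ by the root element $u_\al(1/\al(x))$. The locus in question is the $T(D)$-orbit of this element in the affine Springer fiber of $x$, namely $\{u_\al(z/(t-v))\mid z\ne0\}$. Its closure is a projective line, independent of $x$. This proves the claim.

(b) The fundamental classes of the fibers of $\mathbf C\to\bU$ define a morphism $\om\to\cG$ over $\bU$. By \ref{E:rigid}, it extends uniquely to
\[
\Gamma:\cK_H[2\rho]\to\nu^!\cK_G.
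\]
Over $\bU$ the construction is multiplicative for disjoint divisors. By \ref{E:rigid}, the mapping spaces over the loci of disjointness are discrete and are determined over $\bU$. So $\Gamma$ is, in a unique way, a morphism of factorization algebras on $\bQ_H$.
\end{Emp}

\begin{Lem} \label{L:rankone}
The cone of $\Gamma$ is $\ka$-acyclic at every point where $e=0$.
\end{Lem}

\begin{proof}
By factorization we may assume that $Z$ is a single point $v$. Suppose first that $\fR$ vanishes at $v$. The affine Springer fiber for $H$ is $\La$. The one for $G$ is the union of the $\La$-translates of the line in \ref{E:Gamma}(a), which joins two lattice points differing by $\al^\vee$ (see \cite{GKM1}). Its nonzero homology groups are
\[
H_2=E[\La],\qquad H_0=E[\La]/(1-\al^\vee).
\]
The map $\Gamma$ is $\La$-equivariant, so it is an isomorphism onto $H_2$. Since $\ka(\al^\vee)\ne1$, the group $H_0$ vanishes at $\ka$.

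Suppose now that $\fR$ does not vanish at $v$, and let $x\in\ft$ lie over the value of the invariants at $v$. The centralizers of $x$ in $G$ and $H$ have the same root datum; call this group $L$. Near the image of $x$, the space $\fc_L$ is \'etale over $\fc$ and $\fc_H$, and both $[\fg/G]$ and $[\fh/H]$ pull back to $[\Lie L/L]$.

After a further \'etale localization, the two Kostant sections become isomorphic. We obtain an isomorphism of the pullbacks of $[\fh/H]$ and $[\fg/G]$ which extends our identification of the regular loci. Over an \'etale neighborhood in $\bB_H$, it gives an isomorphism $\cK_H\simeq\nu^!\cK_G$ which agrees with $\Gamma$ over $\bU$. By \ref{E:rigid}, it equals $\Gamma$.
\end{proof}

\begin{Emp} \label{E:marked}
{\bf The marked version.} By base change, the sheaf $\cS_G$ corresponds under Theorem \ref{T:abel} to the module $\cK^\circ_G:=q_!\om_{\bX^\circ}$. So $\cK^\circ_G$ carries a right $\wt W$-action.

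Over $Z=\emptyset$, the map $\bX^\circ\to\bQ^\circ$ is the $\wt W$-torsor of \cite[4.2]{BKV}. It classifies a lift of $a$ to $\ft$, together with an extension of the $T$-torsor $P$ across $0$. The torsor for $H$ is the part where the lift is compatible with the given point of $\fc_H$. This inclusion gives a map $\Gamma_0$ over $Z=\emptyset$, hence a map $\Gamma_0\boxtimes\Gamma$ over the open locus $0\notin Z$.

Outside this locus $e\ge1$. So, as in \ref{E:rigid}, the map extends uniquely to
\[
\Gamma^\circ:\cK^\circ_H[2\rho]\to\nu^!\cK_G^\circ,
\]
and the mapping spaces involved are discrete. Hence $\Gamma^\circ$ is $\wt W_H$-equivariant and $\Gamma$-linear. It induces a map
\[
\wt\Gamma^\circ:\cK^\circ_H[2\rho]\otimes_{\wt W_H}E[\wt W]\to\nu^!\cK_G^\circ,
\]
which is an isomorphism over $Z=\emptyset$. Its source is a finite sum of copies of $\cK^\circ_H[2\rho]$.
\end{Emp}

\subsection{Acyclicity}

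\begin{Thm} \label{T:acyclic}
The cones of $\Gamma$ and $\wt\Gamma^\circ$ are $\ka$-acyclic at all points.
\end{Thm}

\begin{proof}
We treat $\Gamma$ first and then $\wt\Gamma^\circ$, by the same induction on $\deg Z$. Let $\cN$ be the cone. Outside $\Sigma$ the assertion follows from factorization and induction. Where $e=0$, it follows from Lemma \ref{L:rankone} and \ref{E:marked}.

It remains to consider the open and closed part of $\Sigma$ given by one stratum $(w,\br)$ of $G$ with $e\ge1$. Write $\dt$ for its value of $\dt_G$. Let $\cF$ be an object of type $\ka$ in the heart, on the corresponding part of $\bQ_H$.

By Corollary \ref{C:orth}(b), we have $\Hom(\nu^!\cK_G,i_*\cF)=\Hom(\cK_G,i_*\nu_*\cF)$. By Proposition \ref{P:estimate} for $G$, this complex lies in degrees $\ge2\dt+2$. By the same proposition for $H$, the complex $\Hom(\cK_H[2\rho],i_*\cF)$ lies in degrees $\ge2\dt_H+2+2\rho=2\dt+2$. The marked versions are identical. By Corollary \ref{C:orth}(a), $\Hom(j_*j^!\cN,i_*\cF)=0$. Therefore
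\begin{equation} \label{Eq:bound}
\Hom(i^!\cN,\cF)=\Hom(\cN,i_*\cF)\quad\text{lies in degrees }\ge2\dt+2.
\end{equation}

Suppose that $i^!\cN$ is not $\ka$-acyclic on our stratum. Let $m$ be the largest degree in which its cohomology object $\cN^m$ is not $\ka$-acyclic. The source and the target of our morphism have stalks in degrees $\ge-2\dt$, so $m\ge-2\dt-1$.

Take $\cF:=\cN^m/\fm_\ka\cN^m$, which is defined by \ref{E:flat}(c) and descent. The stalks of $\cN^m$ are finitely generated over $E[\Pi_x]$, so $\cF\ne0$ by Nakayama's lemma. By Corollary \ref{C:orth}(a), $\Hom(\tau^{>m}i^!\cN,\cF)=0$. Hence
\[
H^{-m}\Hom(i^!\cN,\cF)=H^0\Hom(\cN^m,\cF)\ne0.
\]
Since $-m\le2\dt+1$, this contradicts \eqref{Eq:bound}.
\end{proof}

\section{Proofs of the main results}

By Theorem \ref{T:abel} and Proposition \ref{P:formal}, we view constructible sheaves on $\cY_G$ and $\cY_H$ as factorization modules. Such modules are bounded over each $\Div^d$.

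\subsection{The block decomposition}

The following finiteness statement is proved in Section \ref{S:cons}. Its proof uses Theorem \ref{T:A}(a).

\begin{Prop} \label{P:cons}
The functors $\eta_d^*$ preserve constructible sheaves.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{T:A}]
(a) Let $\cM$ and $\cM'$ come from distinct blocks $[\ka]$ and $[\ka']$. By Lemma \ref{L:glue}, $\Hom(\cM,\cM')$ is a limit of finite extensions of the complexes $\Hom(\cM_d,i_*i^!\cM'_d)$.

\'Etale locally, $i^!\cM'_d$ is a sum of sheaves of types $\theta$ with values in $W\ka'$. By \ref{E:flat}(d), every $\theta'$ in $(*)$ takes values in $W\ka'$. On the stalks of $\cM_d$, the factor of $\Pi_x$ at the marked point acts through characters with values in $W\ka$. So $(*)$ holds, and these complexes vanish.

By \ref{E:flat}(c), a constructible sheaf on $\cY_{G,\le d}$ is a finite extension of objects of the blocks. Orthogonality makes it a direct sum. The decompositions are unique, hence compatible as $d$ grows.

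(b) The perverse truncations preserve constructibility on each stratum \cite[6.3]{BKV}. The glued truncations on $\cY_{G,\le d}$ are built from those on $\cY_{G,\le d-1}$ and $\cY_{G,d}$, using $j^!$, $j_*$, $\eta_{d*}$ and $\eta_d^*$. By Proposition \ref{P:cons}, they preserve constructibility. They preserve the blocks by (a), since both halves of a $t$-structure are closed under direct summands.
\end{proof}

Theorem \ref{T:A} also holds on $\cY_H$. Indeed, each $\cY_{H,\le d}$ is a finitely presented open substack of $[\fC_{H,\bullet}/\cL H]$, and $*$-extension from it preserves constructibility and blocks.

\subsection{The equivalence}

\begin{proof}[Proof of Theorem \ref{T:B}]
{\bf Step 1: one stratum.} By \ref{E:lifts}, the sheets of $\nu$ over $d[0]$ are the flat characters with values in $W\ka$. By \ref{E:flat}(c), the functors $\cF\mapsto(\nu^!\cF)_\ka$ and $\nu_*$ are mutually inverse equivalences. They relate constructible sheaves on $\bQ^\circ_{d[0]}$ with characters in $W\ka$ to constructible sheaves of type $\ka$ on $\bQ^\circ_{H,d[0]}$. The same holds for $\nu_d$. By Proposition \ref{P:formal}(b), the two equivalences are compatible with pullback.

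{\bf Step 2: a category of pairs.} Let $\mathcal C_G\subset\Mod(\cK_G)$ and $\mathcal C_H\subset\Mod(\cK_H[2\rho])$ consist of the modules whose restrictions to all fibers over $d[0]$ lie in the categories of Step 1. Let $\cP$ be the category of triples $(\cM_H,\cM_G,u)$ such that
\begin{itemize}
\item $\cM_H\in\mathcal C_H$ and $\cM_G\in\mathcal C_G$;
\item $u:\cM_H\to\nu^!\cM_G$ is a $\Gamma$-linear map;
\item $u$ identifies $i^!\cM_H$ with $(\nu^!i^!\cM_G)_\ka$.
\end{itemize}
We claim that both projections $\mathcal C_H\leftarrow\cP\to\mathcal C_G$ are equivalences. We prove this for the truncated categories, by induction on $d$.

Fix a triple in degrees $\le d-1$, a sheaf $\cF_G$ over $d[0]$ as in Step 1, and put $\cF_H:=(\nu^!\cF_G)_\ka$. By Lemma \ref{L:glue}, the extensions of $\cM_H$ and $\cM_G$ to degree $d$ are governed by the outer terms of the diagram
\begin{equation} \label{Eq:span}
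\Hom(\cM_H^\sharp,i_*\cF_H)\overset{\al}{\longrightarrow}\Hom(\cM_H^\sharp,i_*\nu^!\cF_G)\overset{\beta}{\longleftarrow}\Hom(\cM^\sharp_G,i_*\cF_G).
\end{equation}
Here $\beta$ is $\nu^!$ followed by composition with $u^\sharp$. An extension of $u$ is a homotopy between the two images in the middle term. So the extensions of the triple are governed by the fiber product of \eqref{Eq:span}. By Step 1 and induction, it suffices to show that $\al$ and $\beta$ are isomorphisms.

{\bf Step 3: the map $\al$.} The complement of $\cF_H$ in $\nu^!\cF_G$ is \'etale locally a sum of sheaves of types $\theta\ne\ka$. By \ref{E:flat}(d), a character $\theta'$ as in $(*)$ differs from $\ka$ at every point of $\wt D^*$. On the stalks of $\cM_H^\sharp$, the factor of $\Pi_x$ at the marked point has $\ka$ as its only character. So $(*)$ holds, and $\al$ is an isomorphism by Theorem \ref{T:orth}.

{\bf Step 4: the map $\beta$.} Since $\cF_G=\nu_*\cF_H$, the map $\al^{-1}\beta$ is the composition
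\[
\Hom(\cM_G^\sharp,i_*\nu_*\cF_H)\to\Hom(\nu^!\cM_G^\sharp,i_*\cF_H)\to\Hom(\cM_H^\sharp,i_*\cF_H).
\]
The first arrow is an isomorphism by Corollary \ref{C:orth}(b). Outside $\Sigma$, a stalk of $u^\sharp$ is the tensor product of a stalk of $u$ at the marked point and a stalk of $\Gamma$. The first is an isomorphism at $\ka$ by the definition of $\cP$, and the second by Theorem \ref{T:acyclic}. So the cone of $u^\sharp$ is $\ka$-acyclic, and the second arrow is an isomorphism by Corollary \ref{C:orth}(a).

{\bf Step 5: definition of $\Phi$.} We have shown that $\mathcal C_G\simeq\mathcal C_H$. On $\bQ_H$ and $\bQ_H^\circ$, the function $\rho$ is locally constant and additive in disjoint divisors. So the shift by $[-2\rho]$ identifies $\Mod(\cK_H[2\rho])$ with $\Mod(\cK_H)$. By Step 1 and Proposition \ref{P:formal}(a), the composite functor matches the images of $\cD_c(\cY_G)_{[\ka]}$ and $\cD_c(\cY_H)_{[\ka]}$. This defines $\Phi$ and its truncations, and \eqref{Eq:Phi} holds by construction.

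{\bf Step 6: exactness.} By \cite[7.1.3]{BKV}, a sheaf on $\cY_G$ lies in ${}^p\cD^{\ge0}$ if and only if its $!$-restriction to each stratum $(w,\br)$ lies in perverse degrees $\ge-d-a_{w,\br}$.

For $H$, the discriminant has valuation $d-2\rho$. The components of $\cY_{H,d}$ have codimension $a_{w,\br}-a^H$ in the $H$-strata, by \ref{E:gkm}(c). So by \cite[Lemma 6.4.4]{BKV}, the corresponding bound on these components is $-d+2\rho-a_{w,\br}$.

The equivalence of Step 1 is perverse $t$-exact, since $\nu_d$ is finite \'etale. By \eqref{Eq:Phi}, the equivalence $\Phi$ identifies the subcategories ${}^p\cD^{\ge0}$. By Theorem \ref{T:A}(b), it is $t$-exact.
\end{proof}

\subsection{Grothendieck--Springer sheaves}

\begin{Emp} \label{E:inputs}
{\bf Recollections.} We use two known facts about a finite-dimensional representation $V$ of $\wt W$.

(a) The sheaf $\cS_{G,V}$ is constructible. This follows from \cite[Th\'eor\`eme 4.3.15]{Bo}; see also \cite[0.3(c), 0.4(a)]{BKV2}.

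(b) The action of $\wt W$ on the stalks of $\cS_G$ is Lusztig's action (compare \cite[Section 3]{BKV2}). By \cite[Theorem 2]{Y2}, each homology group of an affine Springer fiber has a finite invariant filtration, on whose graded pieces $E[\La]^W$ acts through $E[\Pi_\gamma]$. Hence every character occurring in a stalk of $\cS_{G,V}$ is conjugate to a weight of $V$. Our conventions are such that on the open stratum the stalk is $V|_\La$.
\end{Emp}

\begin{proof}[Proof of Theorem \ref{T:C}]
By \ref{E:inputs}, the sheaves $\cS_{G,V'}=\cS_G\otimes^L_{\wt W_H}V$ and $\cS_{H,V}$ are constructible and lie in the blocks of $\ka$. The map $u:=\Gamma^\circ\otimes^L_{\wt W_H}V$ is a $\Gamma$-linear map between the corresponding modules. It suffices to show that it defines an object of $\cP$, that is, that its cone is $\ka$-acyclic.

The module $V$ is perfect over $E[\wt W_H]$. So by Theorem \ref{T:acyclic}, the cone of $\wt\Gamma^\circ\otimes^L_{\wt W_H}V$ is $\ka$-acyclic. The source of this map is attached to the representation $V'|_{\wt W_H}=V\oplus V''$, and $u$ is its restriction to the first summand. By (C), $\ka$ is not a weight of $V''$. So the second summand is $\ka$-acyclic, by \ref{E:inputs}(b) for $H$.
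\end{proof}

\part{Appendix}
\appendix

\section{Completion of proofs}

\subsection{Proof of Lemma \ref{L:patch}} \label{S:patch}

The functor of torsors on $\A^1\smallsetminus Z^+$, equipped with an isomorphism with $\wt D^*$ over $D^*$, commutes with filtered colimits. By Artin approximation, we may replace $S$ by the spectrum of a complete noetherian local ring $(A,\fm)$ with residue field $k$. We may assume that the closed fiber of $Z^+$ is supported at $0$. Let $f$ be the equation of $Z^+$. Then $D=\Spec A\{t\}$, and its $f$-adic completion is $\Spec A[[t]]$.

Put $A_n:=A/\fm^n$. The pullback of $\ft\to\fc$ is a finite flat $W$-covering of $A_n[[t]]$, which is \'etale over $A_n((t))$. There it is the constant deformation of a union of Kummer coverings, compatibly in $n$. Glue it to the same Kummer coverings of $\Spec A_n[t^{-1}]$. By Grothendieck's existence theorem, we obtain a finite flat covering of $\PP^1_A$ with a $W$-action.

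Its discriminant divisor is finite over $A$, so it is the union of its parts in $\Spec A[[t]]$ and $\Spec A[[t^{-1}]]$. Hence the covering is a $W$-torsor outside $Z^+\cup\infty$. By construction it agrees with $\wt D^*$ over $A[[t]][1/f]$. The rings $A\{t\}[1/f]$ and $A[[t]][1/f]$ have equivalent categories of finite \'etale coverings (see \cite{El} and \cite[Proposition 5.4.53]{GR}). This proves the lemma. \qed

\subsection{Proof of Lemma \ref{L:newton}} \label{S:newton}

Identify $\fc_H$ and $\fc$ with affine spaces. Then $\det d\nu$ is a nonzero multiple of $\fR$. Fix an $S$-point $(Z,a)$, and let $f$ be the equation of $Z^+$. Write a possible lift of $a$ as $x_0+f^2y$, where $x_0$ is a polynomial of degree $<2\deg f$. We impose two conditions on $x_0$.

The first is the closed condition $\nu(x_0)\equiv a\pmod{f^2}$. It implies that $\fD(\nu(x_0))$ generates the ideal of $Z$. So $\fR(x_0)$ divides $f$, and the matrix $N:=f\cdot(d\nu_{x_0})^{-1}$ is integral.

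By Taylor's formula, the equation $\nu(x_0+f^2y)=a$ is now equivalent to
\[
f^3\bigl(y+fNQ(y)\bigr)=N\bigl(a-\nu(x_0)\bigr),
\]
where $Q$ is a polynomial map. The second condition is that the right side be divisible by $f^3$, which is again closed. When it holds, Hensel's lemma gives a unique solution $y$. So the lifts form a closed subscheme of an affine space over $S$.

If two lifts agree modulo an ideal of square zero, their difference is killed by $d\nu$, hence by $f$. So they are equal, and the map is unramified. \qed

\subsection{Proof of Proposition \ref{P:cons}} \label{S:cons}

Let $\cF$ be constructible. By Theorem \ref{T:A}(a), we may assume that it lies in a block $[\ka]$.

{\bf Step 1.} We claim that $\om_{\cY_G}$ lies in the thick subcategory generated by $\cS_G$. The argument is the usual contraction of the building (compare \cite{BeKV}). For a standard parahoric subgroup $P$, let $\cS_P$ be the pushforward of $\om$ from $[\Lie(P)_\bullet/P]$. It is a direct summand of $\cS_G$, by finite Springer theory.

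Let $\cS^0$ be the pushforward of $\om$ from $[\fC_\bullet/(\cL G)^0]$, which is a torsor under $\Omega:=\pi_0(\cL G)$. Then $\om=\cS^0\otimes^L_\Omega E$, and $E$ is a perfect $E[\Omega]$-module. So it suffices to show that the map from the finite colimit $\on{colim}_P\cS_P$ to $\cS^0$ is an isomorphism. As $\fp$ is ind-fp-proper and surjective, we may check this after pullback to $\Lie(I)_\bullet$.

Filter each $\cL G/P$ by the dimension of $I$-orbits. If $w$ is minimal in $wW_P$, then $IwI/I\simeq IwP/P$ and $\Lie(I)\cap w\Lie(P)=\Lie(I)\cap w\Lie(I)$. So the contribution of $w$ to the graded diagram is constant on the $P$ for which $w$ is minimal, and zero on the others.

Its colimit is a multiple of the homology of the closed alcove relative to the union of the walls which are descents of $w$. If $w$ has positive length, these walls exist and have a common point, so the homology vanishes. The elements of length zero give $\cS^0$. This proves the claim.

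By the projection formula, $\cF$ lies in the thick subcategory generated by $\fp_!\fp^!\cF$.

{\bf Step 2.} Fix a stratum $(w,\br)$. By \cite[Corollary 4.1.10]{BKV}, it has the finite \'etale covering $\cY':=[\ft_{w,\br}/(\cL T_w)_{\on{red}}]$. The pullback to $\ft_{w,\br}$ of a sheaf on $\cY'$ carries an action of the lattice $\La^w\subset T_w(k((t)))$. Call the sheaf {\em coherent} if this pullback lies in the thick subcategory of modules generated by the $E[\La^w]\otimes\cG$ with $\cG$ constructible. Such modules are compact, and they come from a quotient of $\ft_{w,\br}$ of finite type.

Let $\cN$ be the pullback of $\eta_d^*\cF$ to $\cY'$. We claim that it is coherent. By Step 1, we may replace $\cF$ here by $\fp_!\fp^!\cF$. The functor $\eta_d^*$ commutes with $\fp_!$ \cite[Corollary 5.5.4]{BKV}, and it preserves constructibility on the placid stack $[\Lie(I)_\bullet/I]$.

So our module is the pushforward of an equivariant constructible sheaf along the family $X\to\ft_{w,\br}$ of affine Springer fibers. The lattice $\La^w$ acts freely on $X$, with fp-proper quotient \cite[Corollary 4.3.4]{BKV}. A torsor under a lattice is trivial over every field, so $X\to X/\La^w$ is trivial along a finite constructible stratification. The claim follows.

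{\bf Step 3.} Choose elements $g_1,\dots,g_n\in T_w(k((t)))$ which generate $\Pi:=\pi_0(\cL T_w)$ and include a basis of $\La^w$. They act on the identity functor of $\cD(\cY')$. Let $\theta$ be a character of $\Pi$ which does not lie over $[\ka]$, and let $\cN_\theta$ be the iterated cone of the endomorphisms $g_l-\theta(g_l)$ of $\cN$.

By Step 2, $\cN_\theta$ is constructible, and $\theta$ is its only character. By adjunction and Theorem \ref{T:A}(a), the natural map $\cN\to\cN_\theta$ vanishes. Apply Nakayama's lemma to the top cohomology of each stalk of $\cN$, localized at $\theta$. It follows that $\cN$ is $\theta$-acyclic everywhere.

So the stalks of $\cN$ are supported on a fixed finite set of characters. For each basis element $g$ of $\La^w$, there is thus a nonzero polynomial $f$ such that inverting $f(g)$ kills all stalks. Our module comes from a scheme of finite type, so inverting $f(g)$ kills the module itself. By compactness, a power of $f(g)$ acts on it by zero. The module is therefore a retract of the iterated cone of such powers, and this cone is constructible. Since $\ft_{w,\br}$ covers the stratum, $\eta_d^*\cF$ is constructible. \qed

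\end{document}
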